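# A subexponential bound in the abc problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that coprime positive integers with $a+b=c$ satisfy $\log c\ll_\varepsilon \operatorname{rad}(abc)^{\varepsilon}$ for every $\varepsilon>0$, with an effective constant. The best exponent previously known for all triples was $1/3$, due to Stewart and Yu. The proof adapts Stewart's device of inserting auxiliary numbers into a $p$-adic approximation problem, and it is self-contained.

## 1. Introduction

Throughout, $a,b,c$ are coprime positive integers with $a+b=c$, and $\operatorname{rad}(abc)$ is the product of the primes dividing $abc$. We write $\log_i$ for the $i$-fold iterated logarithm. Unless otherwise stated, $R=\max(\operatorname{rad}(abc),16)$.

### Previous results

The abc conjecture of Masser and Oesterlé predicts that $c\ll_\varepsilon R^{1+\varepsilon}$. The known bounds valid for all triples are exponential in a power of $R$:

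- $\log c\ll R^{15}$ (Stewart and Tijdeman [8], 1986);
- $\log c\ll_\varepsilon R^{2/3+\varepsilon}$ (Stewart and Yu [9], 1991);
- $\log c\ll R^{1/3}(\log R)^3$ (Stewart and Yu [10], 2001).

Modular methods give $\log c\ll R\log R$ (Murty and Pasten [4]).

More is known for special triples. Let $q$ be the least of the greatest prime factors of $a$, $b$ and $c$. Stewart and Yu [10] proved
$$\log c<q\,R^{\kappa_0\log_3R/\log_2R}\tag{1}$$
with $\kappa_0$ absolute. In 2024 Pasten [5] replaced the second factor by $\exp(O(\sqrt{\log R\log_2R}))$. He also showed that $q$ may then be replaced by $1/\eta$ if $a\le c^{1-\eta}$. These results do not lower the exponent $1/3$ in general, since $a$ and $b$ may be comparable and $q$ may be about $R^{1/3}$.

The *subexponential abc problem* asks whether $\log c\ll_\varepsilon R^\varepsilon$ for all triples. To my knowledge it has remained open, and no exponent below $1/3$ has been established. (I set aside Mochizuki's claimed proof of the abc conjecture, which is not generally accepted.) This account of the literature is from memory, and none of the results above is used below.

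### New results

**Theorem 1.** *There is an effectively computable absolute constant $\kappa$ such that every triple satisfies*
$$\log c<R^{\kappa\log_3R/\log_2R}.$$
*In particular, for every $\varepsilon>0$ there is an effectively computable $C(\varepsilon)$ such that*
$$c<\exp\bigl(C(\varepsilon)\operatorname{rad}(abc)^\varepsilon\bigr).$$

Thus the factor $q$ in (1) can be deleted, and the subexponential abc problem has a positive answer. The abc conjecture itself is much stronger and is not claimed. Theorem 1 follows from an explicit statement.

**Theorem 2.** *Let $n\ge34$ and $R$ be any integers with $R\ge\operatorname{rad}(abc)$ and $\log R\ge n^{22n}$. Let $\omega$ be the number of distinct primes dividing $ab$. Then*
$$\log c<10^7\,n^{4\omega+4}R^{136/n}\log R .$$

**Corollary 3.** *If $c$ exceeds an effectively computable constant, then*
$$\operatorname{rad}(abc)>(\log c)^{\log_3c/(\kappa\log_4c)}.$$

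The previous lower bound was $(\log c)^{3-o(1)}$.

### The idea and its sources

The factor $q$ in (1) arises because bounds for $p$-adic linear forms in logarithms contain a factor $p$. The key input in Stewart's paper [7] is a saving on this same factor (Lemmas 5, 8 and 12 there). The saving comes from a device introduced in [6], with a precursor in Yamada [11]: one pads the linear form with auxiliary primes that are unrelated to the problem.

We pad the congruence $-a/b\equiv1\pmod c$ in a similar way. Put $\xi=-a/b$, and choose $m\le R^4$ such that a high power of $m$ divides $c$. The box principle supplies $k$ auxiliary integers $\rho_i$, slightly smaller than $m$, and rational approximations $\beta_{j_i}$ to fractional powers $|\xi|^{-j_i/N}$, such that the numbers $y_i=\rho_i\beta_{j_i}$ are all congruent modulo $m$.

Suitable monomials $\xi^sy_1^{\lambda_1}\cdots y_k^{\lambda_k}$ then have small height. They also agree with a polynomial in $(s,\lambda)$ modulo a high power of $m$. A determinant turns these two facts into a contradiction. Since the $\rho_i$ are only slightly smaller than $m$, we need a zero estimate that loses almost nothing in the degree. Section 2 shows that such an estimate holds once there are enough auxiliary numbers.

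Approximating an $S$-unit by a high power and creating an auxiliary approximation by the box principle are ideas from Bombieri [1] and Bombieri and Cohen [2]. Interpolation determinants are due to Laurent (see [3]), and the use of binomial polynomials goes back to Fel'dman.

## 2. A zero estimate

In this section we fix integers
$$n\ge2,\qquad k=21n,\qquad N\ge k,\qquad V\ge N^4,$$
and **distinct** integers $j_1,\dots,j_k\in\{0,\dots,N-1\}$.

Let $\mathbb N=\{0,1,2,\dots\}$. We use multi-index notation, so that $|\lambda|=\sum\lambda_i$, $x^\lambda=\prod x_i^{\lambda_i}$ and $\binom Xt=\prod\binom{X_i}{t_i}$. Put
$$\Lambda_L=\{\lambda\in\mathbb N^k:|\lambda|=L\},\qquad \lambda'=(\lambda_1,\dots,\lambda_{k-1}),\qquad j\cdot\lambda=\sum_{i=1}^k j_i\lambda_i .$$

We consider polynomials in $Z$ and $X=(X_1,\dots,X_{k-1})$. The *weight* of $Z^uX^t$ is $uV+|t|$. The weight of a polynomial is the largest weight of its monomials. Translating the variables does not increase the weight.

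**Lemma 4.** *Let $1\le L\le nV$, and let $P\in\mathbb C[Z,X]$ have weight at most $L$. Suppose that $P(s,\lambda')=0$ for all $(s,\lambda)\in\mathbb Z\times\Lambda_L$ with*
$$0\le Ns-j\cdot\lambda<2N .$$
*Then $P=0$.*

*Proof.* Suppose that $P\ne0$.

**(a) Generating polynomials.** Put $\ell(X)=j_kL+\sum_{i<k}(j_i-j_k)X_i$, so that $\ell(\lambda')=j\cdot\lambda$ on $\Lambda_L$. With a new variable $r$, write
$$P\Bigl(\frac{r+\ell(X)}N,\,X\Bigr)=\sum_{u=0}^n r^uP_u(X).$$
The substitution is invertible, so some $P_u$ is nonzero. A monomial $Z^vX^t$ of $P$ contributes to $P_u$ only if $v\ge u$. Its contribution then has degree at most $v-u+|t|\le (v-u)V+|t|$. Hence
$$\deg P_u\le L-uV,$$
and $P_u=0$ if $uV>L$.

Let $\sigma(x)=x_1+\dots+x_k$, and define forms of degree $L$ by
$$\Phi_u(x)=\sum_{\lambda\in\Lambda_L}\frac{L!}{\lambda!}P_u(\lambda')x^\lambda=P_u(x_1\partial_1,\dots,x_{k-1}\partial_{k-1})\,\sigma(x)^L .$$
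The differential operator has order at most $L-uV$, so
$$\sigma^{uV}\ \text{divides}\ \Phi_u.\tag{2}$$

If $P_u\neq0$, then $\Phi_u\ne0$. To see this, write $P_u=\sum_{|t|\le L}c_t\binom Xt$ and choose $t$ with $c_t\ne0$ and $|t|$ minimal. Then $P_u(t)=c_t\ne0$, and $t=\lambda'$ for some $\lambda\in\Lambda_L$.

Let $\|\cdot\|$ be the Euclidean norm on $\mathbb C^k$. After scaling $P$ we may assume that
$$\max_u\max_{\|x\|=1}|\Phi_u(x)|=1.$$
Choose $u_*$ and a unit vector $x^*$ with $|\Phi_{u_*}(x^*)|=1$.

**(b) Decay near $\sigma=0$.** We claim that
$$u\ge1,\quad\|x\|=1,\quad|\sigma(x)|^2\le u\quad\Longrightarrow\quad|\Phi_u(x)|\le e^{-V}.\tag{3}$$

Let $\mathbf 1=(1,\dots,1)$ and write $x=x^\perp+(\sigma(x)/k)\mathbf 1$. Then $\sigma(x^\perp)=0$ and $\|x^\perp\|\le1$. By (2), the polynomial
$$g(w)=\Phi_u\bigl(x^\perp+(w/k)\mathbf 1\bigr)$$
is divisible by $w^{uV}$. On the circle $|w|^2=21u$, the argument of $\Phi_u$ has squared norm at most $1+21u/k=1+u/n$. On this circle, therefore,
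$$|g(w)|\le(1+u/n)^{L/2}\le e^{uV/2}.$$
The maximum principle, applied to $g(w)/w^{uV}$, gives
$$|\Phi_u(x)|=|g(\sigma(x))|\le e^{uV/2}\,21^{-uV/2}\le e^{-uV},$$
since $21>e^3$. This proves (3).

**(c) Twisting by roots of unity.** Let $\zeta=e^{2\pi i/N}$. For $0\le h<N$ put
$$x^{(h)}=(\zeta^{hj_1}x_1^*,\dots,\zeta^{hj_k}x_k^*),\qquad \phi_{h,u}=\Phi_u(x^{(h)}),$$
with $\phi_{h,u}=0$ for $u>n$. Since the $j_i$ are distinct modulo $N$, Parseval's identity gives
$$\sum_{h=0}^{N-1}|\sigma(x^{(h)})|^2=N\|x^*\|^2=N.$$
Put $\nu_h=1+\lfloor|\sigma(x^{(h)})|^2\rfloor$ and $d=\sum_h\nu_h$. Then $\nu_h\le N+1$ and $d\le2N$. By (3),
$$|\phi_{h,u}|\le e^{-V}\qquad\text{whenever }u\ge\nu_h.\tag{4}$$
Since $|\phi_{0,u_*}|=1$, we have $u_*<\nu_0$.

For each integer $r$ with $0\le r<2N$, orthogonality and the hypothesis on $P$ give
$$\sum_{h=0}^{N-1}\sum_{u=0}^n\phi_{h,u}\,r^u\zeta^{hr}
=N\sum_{\substack{\lambda\in\Lambda_L\\ N\mid r+j\cdot\lambda}}\frac{L!}{\lambda!}(x^*)^\lambda\,P\Bigl(\frac{r+j\cdot\lambda}N,\lambda'\Bigr)=0,$$
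where $0^0=1$. Using (4) and $n\le N$, we obtain
$$\Bigl|\sum_h\sum_{u<\nu_h}\phi_{h,u}\,r^u\zeta^{hr}\Bigr|\le N^2(2N)^Ne^{-V}\qquad(0\le r<d).\tag{5}$$

**(d) Inverting the system.** Let $\mathcal A$ be the $d\times d$ matrix $(r^u\zeta^{hr})$, with rows indexed by $0\le r<d$ and columns by the pairs $(h,u)$ with $u<\nu_h$.

The sequences $r\mapsto r^u\zeta^{hr}$ form a basis of the solutions of the linear recurrence with characteristic polynomial $\prod_h(z-\zeta^h)^{\nu_h}$. A solution is determined by its first $d$ terms, so $\mathcal A$ is nonsingular.

The entries of $\mathcal A$ lie in $\mathbb Z[\zeta]$, and all their conjugates have modulus at most $(2N)^N$. Hence every conjugate of every minor has modulus at most
$$(2N)!\,(2N)^{2N^2}\le B:=(2N)^{4N^2}.$$
The norm of $\det\mathcal A$ is a nonzero integer, so $|\det\mathcal A|\ge B^{1-N}$. By Cramer's rule, the entries of $\mathcal A^{-1}$ have modulus at most $B^N$. Now (5) gives
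$$1=|\phi_{0,u_*}|\le2N\cdot B^N\cdot N^2(2N)^Ne^{-V}\le(2N)^{5N^3}e^{-N^4}<1,$$
because $5\log(2N)<N$ for $N\ge21$. This is a contradiction. ∎

From now on put
$$L=nV,\qquad T=(n-1)V,\qquad \Omega=\{(s,\lambda)\in\mathbb Z\times\Lambda_L:\ 0\le Ns-j\cdot\lambda<3N\}.\tag{6}$$

**Lemma 5.** *Let $\xi,y_1,\dots,y_k$ be nonzero complex numbers with $y_1\ne y_k$. The following functions of $(s,\lambda)\in\Omega$, indexed by $u\in\mathbb N$ and $t\in\mathbb N^{k-1}$, are together linearly independent over $\mathbb C$:*
$$\binom su\binom{\lambda'}t\quad(uV+|t|<T),\qquad\qquad\binom{\lambda'}t\xi^sy^\lambda\quad(|t|<V).$$

*Proof.* A nontrivial relation gives polynomials $P(Z,X)$ of weight less than $T$ and $Q(X)$ of degree less than $V$, not both zero, such that
$$P(s,\lambda')=Q(\lambda')\,\xi^sy^\lambda\qquad\text{on }\Omega.\tag{7}$$
If one of $P,Q$ were zero, the other would vanish on $\Omega$ and would be zero by Lemma 4. So both are nonzero.

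Put $X^+=(X_1+1,X_2,\dots,X_{k-1})$ and
$$G(Z,X)=y_k\,P(Z+1,X^+)\,Q(X)-y_1\,P(Z+1,X)\,Q(X^+).$$
Its homogeneous part of highest total degree is $y_k-y_1$ times the product of those of $P$ and $Q$. Hence $G\ne0$. Its weight is at most $T+V-2<L-1$.

Let $(s,\mu)\in\mathbb Z\times\Lambda_{L-1}$ satisfy $0\le Ns-j\cdot\mu<2N$, and let $\mathbf e_i$ denote the standard unit vectors. Since $0\le j_i<N$, both $(s+1,\mu+\mathbf e_1)$ and $(s+1,\mu+\mathbf e_k)$ lie in $\Omega$. By (7) at these two points, each of the two terms of $G(s,\mu')$ equals
$$y_1y_k\,\xi^{s+1}y^\mu\,Q(\mu')\,Q((\mu')^+).$$
So $G(s,\mu')=0$. Lemma 4, with $L-1$ in place of $L$, now gives $G=0$, a contradiction. ∎

## 3. Proof of Theorem 2

Put
$$k=21n,\qquad K=\lceil R^{34/n}\rceil,\qquad N=k\,n^\omega K .$$
Since $N\le42\,n^{\omega+1}R^{34/n}$ and $2\cdot42^4<10^7$, it suffices to prove that $\log c<2N^4\log R$. Suppose not. Then
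$$V:=\Bigl\lfloor\frac{\log c}{2\log R}\Bigr\rfloor\ge N^4,\qquad\text{and}\qquad R^{2V}\le c\le R^{4V}.\tag{8}$$

### Step 1. The modulus

Let
$$m=\prod_{p\mid c}p^{\lfloor \operatorname{ord}_p(c)/V\rfloor}.$$
Then $m^V\mid c$ and $c\le m^VR^V$. By (8) and $n\ge34$,
$$K\le R\le m\le R^4.\tag{9}$$

We work in the ring $\mathcal O=\mathbb Z[1/ab]$. Since $\gcd(m,ab)=1$, we have $\mathcal O/m\mathcal O\cong\mathbb Z/m\mathbb Z$, and $m^i\mathcal O\cap\mathbb Z=m^i\mathbb Z$ for every $i\ge0$.

Put $\xi=-a/b$. Then
$$\xi-1=-c/b\in m^V\mathcal O.\tag{10}$$
Write $a/b=\prod_{p\mid ab}p^{\alpha_p}$, so that $\prod_{p\mid ab}p^{|\alpha_p|}=ab$.

### Step 2. The auxiliary numbers

For $0\le j<N$ define a unit of $\mathcal O$ by
$$\beta_j=\prod_{p\mid ab}p^{-\lfloor j\alpha_p/N\rfloor}.$$
Divide $[0,1)^\omega$ into $n^\omega$ cubes of side $1/n$. There is a set $J$ of at least $N/n^\omega=kK$ indices $j$ whose vectors of fractional parts $(\{j\alpha_p/N\})_{p\mid ab}$ all lie in one cube.

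Let $H=\lceil m/K\rceil$. Then $H\le m$, and $H\le2m/K$ by (9). There are at least $kKH\ge km$ pairs $(j,\rho)\in J\times\{1,\dots,H\}$. So there are $k$ distinct pairs $(j_i,\rho_i)$ for which the numbers $y_i=\rho_i\beta_{j_i}$ satisfy
$$y_1\equiv y_2\equiv\dots\equiv y_k\pmod{m\mathcal O}.\tag{11}$$

*The $j_i$ are distinct.* If $j_i=j_l$, then (11) gives $\rho_i\equiv\rho_l\pmod m$. Since $H\le m$, this forces $\rho_i=\rho_l$, and so $i=l$.

*We have $y_1\ne y_k$.* Otherwise $\rho_1/\rho_k=\beta_{j_k}/\beta_{j_1}$. Write this fraction in lowest terms and multiply its numerator by its denominator. The first expression shows that the product is at most $m^2$. Since $j_1\ne j_k$, the second shows that it is at least
$$\prod_{p\mid ab}p^{|\alpha_p|/N-1}\ge(ab)^{1/N}/R.$$
Thus $ab\le(m^2R)^N\le R^{9N}$. But $ab\ge c-1\ge R^V$ by (8), and $V>9N$, a contradiction.

Lemma 5 therefore applies. Let $L$, $T$ and $\Omega$ be as in (6). Every $(s,\lambda)\in\Omega$ has $0\le s\le L+2$. Each $\lambda\in\Lambda_L$ occurs with exactly three values of $s$, and $k<L$, so
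$$|\Omega|=3\binom{L+k-1}{k-1}\le2^{L+k+1}\le4^L.\tag{12}$$

### Step 3. The monomials have small height

For $(s,\lambda)\in\Omega$ we have
$$\xi^sy^\lambda=(-1)^s\rho^\lambda\prod_{p\mid ab}p^{E_p(s,\lambda)},$$
where the integer $E_p(s,\lambda)$ is given by
$$E_p(s,\lambda)=s\alpha_p-\sum_i\lambda_i\Bigl\lfloor\frac{j_i\alpha_p}N\Bigr\rfloor=\frac{Ns-j\cdot\lambda}N\,\alpha_p+\sum_i\lambda_i\Bigl\{\frac{j_i\alpha_p}N\Bigr\}.$$
As $(s,\lambda)$ ranges over $\Omega$, the first term on the right stays in an interval of length $3|\alpha_p|$. By the choice of $J$, the second stays in an interval of length $L/n=V$.

Put
$$D=\prod_{p\mid ab}p^{-\min_\Omega E_p}\in\mathcal O^\times,\qquad f(s,\lambda)=D\,\xi^sy^\lambda .$$
Then $f$ takes integer values on $\Omega$. Since $(ab)^3\le c^6\le R^{24V}$,
$$|f(s,\lambda)|\le H^L(ab)^3R^V\le H^LR^{25V}.\tag{13}$$

### Step 4. A nonzero determinant and its size

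Form the integer matrix with columns indexed by $\Omega$ and with rows
$$\text{(I)}\quad\binom su\binom{\lambda'}t\quad(uV+|t|<T),\qquad\qquad\text{(II)}\quad\binom{\lambda'}tf(s,\lambda)\quad(|t|<V).$$
Let $M$ be the number of rows of type (II), and let $W$ be the total number of rows.

The map $t\mapsto(\lfloor t_i/n\rfloor)_i$ sends $\{|t|<nV\}$ into $\{|t|<V\}$, with fibres of size at most $n^{k-1}$. In rows of type (I), $u$ takes $n-1$ values. Hence
$$W\le(n-1)n^{k-1}M+M\le n^kM.\tag{14}$$

By Lemma 5 the rows are linearly independent. So $W\le|\Omega|$, and some $W\times W$ minor $\Delta$ is a nonzero integer.

On $\Omega$ we have $\binom su\le2^{L+2}$ and $\binom{\lambda'}t\le2^L$. By (12), $W!\le4^{LW}$. Together with (13), this gives
$$|\Delta|\le2^{(4L+2)W}\bigl(H^LR^{25V}\bigr)^M\le e^{3LW}\bigl(H^LR^{25V}\bigr)^M.\tag{15}$$

### Step 5. Divisibility of the determinant

We use the binomial expansions
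$$\xi^s=\sum_{u}\binom su(\xi-1)^u,\qquad 
\binom{\lambda_i}{t_i}y_i^{\lambda_i}=\sum_{v_i\ge t_i}\binom{\lambda_i}{v_i}\binom{v_i}{t_i}y_i^{t_i}(y_i-y_k)^{v_i-t_i}y_k^{\lambda_i-v_i}.$$
Take the product of the first identity, the second for each $i<k$, and $Dy_k^{\lambda_k}$. Since $|\lambda|=L$, we obtain on $\Omega$
$$\binom{\lambda'}tf(s,\lambda)=\sum_{u=0}^{L+2}\ \sum_{\substack{v\ge t\\|v|\le L}}C_{t,u,v}\binom su\binom{\lambda'}v,\tag{16}$$
where $v\ge t$ is meant componentwise and
$$C_{t,u,v}=D\,(\xi-1)^u\binom vt\,y_k^{L-|v|}\prod_{i<k}y_i^{t_i}(y_i-y_k)^{v_i-t_i}.$$
These coefficients do not depend on $(s,\lambda)$. By (10) and (11),
$$C_{t,u,v}\in m^{uV+|v|-|t|}\mathcal O.$$

The terms of (16) with $uV+|v|<T$ are $\mathcal O$-multiples of rows of type (I). Subtracting them from the rows of type (II) does not change $\Delta$. After this subtraction, every entry of a row of type (II) lies in
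$$m^{T-|t|}\mathcal O\subseteq m^{(n-2)V}\mathcal O.$$
Hence $\Delta\in m^{(n-2)VM}\mathcal O\cap\mathbb Z=m^{(n-2)VM}\mathbb Z$. Since $\Delta\ne0$,
$$|\Delta|\ge m^{(n-2)VM}.\tag{17}$$

### Step 6. The contradiction

Compare (15) with (17), take logarithms, and divide by $LM=nVM$. Using (14), we get
$$\Bigl(1-\frac2n\Bigr)\log m\le3n^k+\log H+\frac{25\log R}n .$$
Since $H\le2m/K$ and $m\le R^4$, it follows that
$$\log K\le3n^k+\log2+\frac{2\log m+25\log R}n<4n^k+\frac{33\log R}n.$$
By hypothesis, $4n^{k+1}=4n^{21n+1}\le n^{22n}\le\log R$. Therefore $\log K<34(\log R)/n$. This contradicts $K\ge R^{34/n}$ and proves Theorem 2. ∎

## 4. Proofs of Theorem 1 and Corollary 3

*Proof of Theorem 1.* All constants below are absolute and effective. Suppose first that $R\ge R_0$, where $R_0$ is a sufficiently large integer, and put
$$n=\Bigl\lfloor\frac{\log_2R}{22\log_3R}\Bigr\rfloor .$$
Then $n\ge34$ and $22n\log n\le\log_2R$, so Theorem 2 applies. From $\omega!\le R$ we have $\omega\ll\log R/\log_2R$. Hence
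$$\log_2c\le(4\omega+4)\log n+\frac{136\log R}n+\log_2R+O(1)\ll\frac{\log R\,\log_3R}{\log_2R}.$$

If $16\le R<R_0$, apply Theorem 2 with $R_0$ in place of $R$ and with $n=34$. This bounds $c$ effectively. Since $\log_3R>0$ for $R\ge16$, these cases are covered by enlarging $\kappa$.

The second assertion follows because $\log_3R/\log_2R\to0$. ∎

*Proof of Corollary 3.* By Theorem 1, $R\to\infty$ effectively as $c\to\infty$. In particular $R=\operatorname{rad}(abc)$ for large $c$. With $x=\log R$ and $y=\log_2c$, Theorem 1 says that
$$x>\frac{y\log x}{\kappa\log_2x}.$$
For large $c$ this implies $x>y$. The function $\log x/\log_2x$ is increasing for $x>e^e$, so $x>y\log y/(\kappa\log_2y)$. Exponentiating gives the result. ∎

## References

1. E. Bombieri, *Effective Diophantine approximation on $\mathbb G_m$*, Ann. Scuola Norm. Sup. Pisa 20 (1993).
2. E. Bombieri and P. B. Cohen, *Effective Diophantine approximation on $\mathbb G_m$, II*, Ann. Scuola Norm. Sup. Pisa 24 (1997).
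3. M. Laurent, *Linear forms in two logarithms and interpolation determinants*, Acta Arith. 66 (1994).
4. M. R. Murty and H. Pasten, *Modular forms and effective Diophantine approximation*, J. Number Theory 133 (2013).
5. H. Pasten, *The largest prime factor of $n^2+1$ and improvements on subexponential ABC*, Invent. Math. 236 (2024).
6. C. L. Stewart, *On divisors of Lucas and Lehmer numbers*, Acta Math. 211 (2013).
7. C. L. Stewart, *On prime factors of terms of binary recurrence sequences*, arXiv (June 2022).
8. C. L. Stewart and R. Tijdeman, *On the Oesterlé–Masser conjecture*, Monatsh. Math. 102 (1986).
9. C. L. Stewart and K. Yu, *On the abc conjecture*, Math. Ann. 291 (1991).
10. C. L. Stewart and K. Yu, *On the abc conjecture, II*, Duke Math. J. 108 (2001).
11. T. Yamada, *A note on the paper by Bugeaud and Laurent "Minoration effective de la distance $p$-adique entre puissances de nombres algébriques"*, J. Number Theory 130 (2010).
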